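\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}

\title{Precedence-Constrained Scheduling on Related Machines\\ Has No Constant-Factor Approximation Unless P${}={}$NP}
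\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $\epsilon>0$, it is NP-hard to distinguish two kinds of $n$-vertex digraphs: those that can be ordered so that no arc goes back by more than $\epsilon n$ positions, and those that have an arc from every set of $\epsilon n$ vertices to every such set. This proves the $k$-partite hypothesis of Bazzi and Norouzi-Fard.

It follows that makespan scheduling with precedence constraints on related machines is NP-hard to approximate within any constant. This answers a question from the open problem lists of Schuurman and Woeginger and of Williamson and Shmoys. Assuming only P${}\neq{}$NP, we also obtain the optimal hardness factors $m$ for a fixed number $m$ of unrelated machines, $2$ for identical machines with preemption, and $2$ for min latency set cover. The proof combines a variance bound for monotone Lipschitz functions with an algebraic PCP whose queries sample every fixed set accurately.
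\end{abstract}

\section{Introduction}

Three connected problems are the subject of this paper.

\subparagraph*{Min Latency Set Cover Problem:}
The input is a hypergraph and the output is an ordering of its vertices. A hyperedge pays the position of its last vertex, and the total payment is to be minimized. This is the case $k_e=|e|$ of generalized min sum set cover. It is as hard to approximate as the single-machine problem $1|\mathrm{prec}|\sum w_jC_j$~\cite{Woe03}. Several $2$-approximations are known, and Bhangale and Zhang~\cite{BZ26} recently obtained one by kernel rounding. Amb\"uhl, Mastrolilli and Svensson~\cite{AMS07} ruled out a PTAS unless NP has randomized subexponential-time algorithms. Bansal and Khot~\cite{BK09} proved that $2$ is optimal under a variant of the Unique Games Conjecture with an additional expansion requirement. Their hard instances are bipartite graphs whose two sides either can be processed almost in step, or must be processed almost one after the other.

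\subparagraph*{Scheduling on Related Machines:}
In $Q|\mathrm{prec}|C_{\max}$ there are $m$ machines with speeds $s_i$ and a partially ordered set of jobs with sizes $p_j$. Job $j$ takes time $p_j/s_i$ on machine $i$ and may start once its predecessors have finished. The objective is the time at which the last job finishes. For equal speeds, list scheduling is a $2$-approximation~\cite{Gra66}. For arbitrary speeds, Chudak and Shmoys~\cite{CS99} achieved the ratio $O(\log m)$, and Li~\cite{Li17} improved it to $O(\log m/\log\log m)$. The classical lower bounds come from equal speeds: $4/3$ assuming P${}\ne{}$NP~\cite{LR78}, and $2$ under the Bansal--Khot variant~\cite{Sve11}. Schuurman and Woeginger~\cite{SW99} and Williamson and Shmoys~\cite[Open Problem 8]{WS11} ask whether a constant ratio is possible.

\subparagraph*{The $k$-Partite Problem:}
Bazzi and Norouzi-Fard~\cite{BN15} proposed a many-layer version of the Bansal--Khot instances. Fix $\epsilon,\delta>0$ and integers $k,Q>1$. The input is a graph with layers $V_1,\dots,V_k$ of size $n$ and edges between consecutive layers. The task is to distinguish two cases.
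\begin{itemize}
\item \textbf{Yes:} Each $V_i$ has a partition $V_{i,0},\dots,V_{i,Q-1}$ into parts of size at least $(1-\epsilon)n/Q$, with no edge between $V_{i-1,j'}$ and $V_{i,j}$ when $j<j'$.
\item \textbf{No:} For each $i>1$, any two sets of $\delta n$ vertices in $V_{i-1}$ and $V_i$ are joined by an edge.
\end{itemize}
They hypothesized that this problem is NP-hard for all choices of the constants, and showed that this would rule out a constant ratio on related machines. Even under the Bansal--Khot variant they could establish the hypothesis only for $k=2$. The obstacle is a small set of vertices whose edges are uncontrolled. Such vertices can be placed early in the first layer and late in the last layer, but there is no place for them in a middle layer.

\subsection{Our Results}

The main theorem is a gap for vertex orderings in which every arc of a Yes instance is controlled.

\begin{theorem}\label{thm:main}
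For every $\epsilon\in(0,1)$, it is NP-hard to distinguish the following cases for a digraph on a set $V$ of $n\ge1/\epsilon$ vertices, with a loop at every vertex.
\begin{itemize}
\item \textbf{Yes:} There is a bijection $\pi:V\to[n]$ with $\pi(u)\le\pi(v)+\epsilon n$ for every arc $(u,v)$.
\item \textbf{No:} For all $S,T\subseteq V$ with $|S|,|T|\ge\epsilon n$, there is an arc from $S$ to $T$.
\end{itemize}
\end{theorem}

All our reductions are deterministic. Stacking copies of the digraph gives the next two theorems.

\begin{theorem}\label{thm:partite}
The $k$-partite problem is NP-hard for all $\epsilon,\delta>0$ and $k,Q>1$.
\end{theorem}

\begin{theorem}\label{thm:related}
It is NP-hard to approximate $Q|\mathrm{prec}|C_{\max}$ within any constant factor. The same holds for total weighted completion time, and for both objectives when preemption is allowed.
\end{theorem}

Several exact approximation thresholds follow as well.

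\begin{corollary}\label{cor:tight}
For every $\epsilon>0$, it is NP-hard to approximate
\begin{enumerate}
\item[(a)] precedence-constrained makespan on $m$ unrelated machines within $m-\epsilon$, for every fixed $m\ge2$, even if each job has unit length and only one eligible machine;
\item[(b)] min latency set cover and $1|\mathrm{prec}|\sum w_jC_j$ within $2-\epsilon$;
\item[(c)] precedence-constrained makespan on identical machines within $2-\epsilon$, with or without preemption, even for unit jobs.
\end{enumerate}
\end{corollary}

The factor in (a) is attained by running the jobs one at a time, each on its fastest machine. The factors in (b) and (c) are attained by the algorithms mentioned above.

Related recent work includes the inapproximability results of Guruswami, Ren and Tang~\cite{GRT26} for unit jobs tied to single machines, Bonnet's constant-factor hardness of treewidth~\cite{Bon26}, and an announced proof of the Unique Games Conjecture~\cite{OAIug}. We do not use these results.

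\subsection{Techniques}

The proof passes through the problem of finding a small vertex set that contains many hyperedges. Theorem~\ref{thm:union} gives an arbitrarily large constant gap for this problem, at densities that are small but constant.

To turn this into an ordering gap, we let a vertex of the digraph be a long list of random hyperedges with random weights. Its height is the largest weight of a listed hyperedge that lies inside the intended solution. The difficulty is that \emph{any} equally large family of hyperedges defines a height with the same distribution. We therefore add a second list, of random weighted vertices, each of which passes its weight to all hyperedges containing it. This list usually misses the intended solution. In a No instance, however, every comparable family of hyperedges has a large union, and the second list hides the effect of that family. The weights in the second list have an exponential tail, so that list creates almost no variance of its own. The outcome is that all monotone Lipschitz functions are concentrated. Showing that few single items have a large effect is in the spirit of the sharp threshold theorems of Friedgut and Bourgain~\cite{Fri99}. The combination of a distance function, an $\ell_1$ bound on its gradient and the Efron--Stein method is adapted from the vertex cover reduction in~\cite{OAIvc}.

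The closest predecessor of Theorem~\ref{thm:union} is Khot's quasi-random PCP~\cite{Kho06}, which has subexponential size. We follow its plan of composing an outer test with good sampling properties and a homogeneous linear inner test. To reach polynomial size we use an idea of Mao~\cite{Mao26}: algebraic curves provide a short, well-spread list of directions along which many minors are affine. (Minors also appear in the recent short PCPs of~\cite{GJ26}.) We test low degree along these directions by the self-correction argument of~\cite{RS96}, iterated as in~\cite{BSVW03}. We pack an ideal membership certificate into a single table as in~\cite{ABSSW25}. The inner test uses quadratic functions with product noise, as in~\cite{DG13,KS14}, and its parameters are chosen so that only Fourier coefficients of rank one need to be decoded.

\subsection{Organization}

Section~\ref{sec:order} derives Theorem~\ref{thm:main} from the hypergraph gap. Section~\ref{sec:sched} contains the applications to scheduling. Section~\ref{sec:union} proves the hypergraph gap and can be read on its own.

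\section{The Ordering Gap}\label{sec:order}

\subsection{Starting Problem}

A hypergraph $(A,B)$ has a vertex set $A$ and a multiset $B$ of nonempty hyperedges. Densities refer to the uniform distributions on $A$ and $B$. We prove the following in Section~\ref{sec:union}.

\begin{theorem}\label{thm:union}
For every $C\ge1$ there are $\gamma,\delta\le1/C$, both powers of $1/2$, such that it is NP-hard to distinguish the following cases for a hypergraph $(A,B)$.
\begin{itemize}
\item \textbf{Yes:} Some vertex set of density $\gamma$ contains at least a $\delta$ fraction of the hyperedges.
\item \textbf{No:} Every vertex set of density at most $C\gamma$ contains at most a $\delta/C$ fraction of the hyperedges.
\end{itemize}
\end{theorem}

\subsection{Reduction}

Let $K\ge4/\epsilon$ be a power of two, and set
\[
\zeta=K^{-2},\qquad L=2K^6,\qquad C=2^{L+1}K.
\]
Take an instance of Theorem~\ref{thm:union} for this $C$. After repeating every hyperedge $1/\delta$ times, we may assume that $\delta|B|$ is an integer. Define the integers $M_1=K/\delta$ and $M_2=1/(K\gamma)$.

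A \emph{profile} is a vector in $[0,\infty)^B$, and $\vee$ denotes the coordinatewise maximum. For $e\in B$, let $\chi_e$ be the unit vector at $e$. For $a\in A$, let $\chi_a$ be the indicator vector of the hyperedges containing $a$. Consider the random profile
\[
W=W_1\vee W_2,\qquad W_1=\bigvee_{i=1}^{M_1}s_i\chi_{e_i},\qquad W_2=\bigvee_{j=1}^{M_2}r_j\chi_{a_j}.
\]
Here $e_i\in B$, $a_j\in A$ and $s_i\in[0,1]$ are uniform, $\Pr[r_j>x]=2^{-Lx}$ for $x\ge0$, and all these variables are independent.

The vertices of the digraph are the outcomes of a discrete version of this experiment. A vertex specifies all $e_i$ and $a_j$, a value of $\lfloor Ls_i\rfloor\in\{0,\dots,L-1\}$ for each $i$, and an $L$-bit string for each $j$. The number of leading ones in the $j$th string stands for $\min(L,\lfloor Lr_j\rfloor)$, which has the same distribution. There are
\[
n=(|B|L)^{M_1}(|A|2^L)^{M_2}
\]
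vertices, which is polynomial in the input size and at least $1/\epsilon$. We can couple $W$ with a uniform vertex $v$ so that $v$ determines the rounded profile
\[
w_v(e)=\min\bigl(1,\lfloor LW(e)\rfloor/L\bigr).
\]
There is an arc $(u,v)$ exactly when
\begin{equation}\label{eq:arc}
w_u(e)\le w_v(e)+\zeta\qquad\text{for all }e\in B.
\end{equation}

\subsection{Analysis}

\begin{lemma}\label{lem:yes}
A Yes instance of Theorem~\ref{thm:union} gives a Yes instance of Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
Let $A^*$ be the promised vertex set, and let $B^*$ be a family of hyperedges inside $A^*$ of density exactly $\delta$. Order the vertices by increasing height $H(v)=\max_{e\in B^*}w_v(e)$. By~\eqref{eq:arc}, every arc $(u,v)$ satisfies $H(u)\le H(v)+\zeta$. So it suffices to show that every interval of length $\zeta$ contains the heights of at most $\epsilon n$ vertices.

Some $a_j$ lies in $A^*$ with probability at most $M_2\gamma=1/K$. No $e_i$ lies in $B^*$ with probability $(1-\delta)^{M_1}\le1/K$. Outside these two events, the height equals $\lfloor Ls_i\rfloor/L$ for some $i$ with $e_i\in B^*$. The probability that one of these numbers falls in the interval is at most $M_1\delta(\zeta+1/L)\le2/K$. The total is at most $4/K\le\epsilon$.
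\end{proof}

Call a function $f$ from profiles to $[0,1]$ \emph{admissible} if it is non-decreasing in each coordinate and $|f(w)-f(w')|\le\|w-w'\|_\infty$. For soundness we bound the variance of admissible functions, using the following form of the Efron--Stein inequality.

\begin{fact}[{\cite[Theorem 3.1]{BLM13}}]\label{fact:es}
Let $g,g_1,\dots,g_p$ be bounded functions of $p$ independent variables, where $g_i$ does not depend on the $i$th variable. Then $\Var g\le\sum_i\E(g-g_i)^2$.
\end{fact}

\begin{lemma}\label{lem:budget}
Let $x_1,\dots,x_p\in\{0,1\}^B$ and $s_1,\dots,s_p\ge0$ be independent random variables. Suppose each $s_i$ has a density $\varphi$ with $\Pr[s_i>z]\le c\,\varphi(z)$ for $z>0$. Let $Y=\bigvee_is_ix_i$, and let $Y^{-i}$ be the same maximum without its $i$th term. Then every admissible $f$ satisfies
\[
\sum_{i=1}^p\E\bigl[f(Y)-f(Y^{-i})\bigr]\le c.
\]
\end{lemma}

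\begin{proof}
Fix the $x_i$ and put $g(s)=f(\bigvee_is_ix_i)$. This function is non-decreasing and $1$-Lipschitz for $\|\cdot\|_\infty$, so it is differentiable almost everywhere. Where it is differentiable, the partial derivatives are nonnegative. Their sum is the derivative in the direction $(1,\dots,1)$, and hence is at most $1$. Fixing all weights except $s_i$, we have
\[
\E_{s_i}\bigl[g(s)-g(s)|_{s_i=0}\bigr]=\int_0^\infty\partial_ig(s)|_{s_i=z}\,\Pr[s_i>z]\,dz\le c\,\E_{s_i}\partial_ig(s).
\]
Take expectations and sum over $i$.
\end{proof}

The lemma applies to $W_1$ with $c=1$, and to $W_2$ with $c=1/(L\ln2)\le2/L$.

\begin{lemma}\label{lem:var}
In a No instance of Theorem~\ref{thm:union}, $\Var f(W)\le4/L$ for every admissible $f$.
\end{lemma}

\begin{proof}
For a fixed profile $w$, the function $f(w\vee\cdot)$ is admissible. The increments in Lemma~\ref{lem:budget} lie in $[0,1]$, so Fact~\ref{fact:es} gives
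\begin{equation}\label{eq:inner}
\Var f(w\vee W_2)\le2/L.
\end{equation}
The function $\bar f(w)=\E f(w\vee W_2)$ is also admissible. We show that adding one random hyperedge rarely changes it much.

\begin{claim}\label{claim:boost}
For every profile $w$, at most a $\delta/C$ fraction of the hyperedges $e$ satisfy $\bar f(w\vee\chi_e)-\bar f(w)>1/L$.
\end{claim}

\begin{proof}
For $a\in A$ let $I(a)=\bar f(w\vee\chi_a)-\bar f(w)\ge0$. Apply Lemma~\ref{lem:budget} to $f(w\vee\cdot)$ and a list of $M_2+1$ terms $r_j\chi_{a_j}$. All terms contribute equally, and the last one has weight at least $1$ with probability $2^{-L}$. By monotonicity,
\[
(M_2+1)\,2^{-L}\,\E_aI(a)\le2/L.
\]
By Markov's inequality, the set $A'=\{a:I(a)>1/L\}$ has density at most $2^{L+1}/M_2=C\gamma$. It therefore contains at most a $\delta/C$ fraction of the hyperedges. Any other hyperedge $e$ has a vertex $a\notin A'$. Since $\chi_e\le\chi_a$, we get $\bar f(w\vee\chi_e)-\bar f(w)\le I(a)\le1/L$.
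\end{proof}

Let $I_i=\bar f(W_1)-\bar f(W_1^{-i})\in[0,1]$. The hyperedge $e_i$ is independent of $W_1^{-i}$, and $s_i\le1$. So the claim gives $\Pr[I_i>1/L]\le\delta/C$. By Fact~\ref{fact:es} and Lemma~\ref{lem:budget},
\[
\Var\bar f(W_1)\le\sum_i\E I_i^2\le\frac1L\sum_i\E I_i+\frac{M_1\delta}{C}\le\frac1L+\frac KC\le\frac2L.
\]
The law of total variance and~\eqref{eq:inner} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:yes}, only the No case remains. Suppose $S$ and $T$ have density at least $\epsilon$ and there is no arc from $S$ to $T$. The function
\[
f(w)=1-\min_{u\in S}\,\max_{e\in B}\,\bigl(w_u(e)-w(e)\bigr)_+
\]
is admissible. Let $v$ be the vertex coupled with $W$. If $v\in S$, then $f(W)=1$, because $W\ge w_v$. If $v\in T$, then for each $u\in S$ there is an $e$ with $w_u(e)>w_v(e)+\zeta$. For this $e$ we have $w_v(e)<1$, so $W(e)<w_v(e)+1/L$. Thus $f(W)\le1-\zeta+1/L\le1-\zeta/2$. With $W'$ an independent copy of $W$,
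\[
\Var f(W)=\tfrac12\E\bigl(f(W)-f(W')\bigr)^2\ge\frac{\epsilon^2\zeta^2}{4}\ge\frac4{K^6}=\frac8L.
\]
This contradicts Lemma~\ref{lem:var}.
\end{proof}

\section{Hardness of Scheduling with Precedence Constraints}\label{sec:sched}

Take a digraph from Theorem~\ref{thm:main} with parameter $\eta$, and put $b=\lfloor\eta n\rfloor$. Note that $b+1\le2\eta n$. The \emph{$k$-layer graph} has vertex set $[k]\times V$. It has an edge from $(i-1,u)$ to $(i,v)$ for every arc $(u,v)$ and every $i>1$.

\begin{proof}[Proof of Theorem~\ref{thm:partite}]
Use the $k$-layer graph with $\eta\le\min(\delta,\epsilon/((k+1)Q))$. The No case is immediate. In the Yes case, the quantity $t(i,v)=\pi(v)-1+(i-1)b$ does not decrease along edges. Put $(i,v)$ into the part with index $\min(Q-1,\lfloor Q\,t(i,v)/n\rfloor)$. No edge leads to a part with a smaller index, and every part has at least $n/Q-kb-1\ge(1-\epsilon)n/Q$ vertices.
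\end{proof}

The next reduction is that of~\cite{BN15}. We include its analysis in a form that allows preemption.

\begin{proof}[Proof of Theorem~\ref{thm:related}]
Fix $k\ge2$, and let $\eta=1/(8k)$ and $R=kn^2$. For $i\in[k]$, machine class $i$ consists of $R^{2(k-i)}$ machines of speed $R^i$. Replace each vertex $(i,v)$ of the $k$-layer graph by a \emph{bundle} of $R^{2(k-i)}$ jobs of size $R^i$. An edge makes all jobs in its first bundle precede all jobs in its second. The instance has polynomial size. Class $i$ can do one layer-$i$ bundle's worth of work per unit of time.

In the Yes case, run bundle $(i,v)$ on class $i$ in the unit time slot $\pi(v)+(i-1)(b+1)$. This is feasible, and the makespan is at most $(1+2k\eta)n\le2n$.

In the No case, consider a schedule of makespan at most $kn$, possibly preemptive. Machines slower than class $i$ process at most a fraction $kn/R=1/n$ of each job in layer $i$, and so at most one bundle's worth of that layer. The faster machines have total speed at most $2R^{2k-i-1}$, while a bundle has total size $R^{2k-i}$. So they too process at most one bundle's worth of layer $i$.

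Let $t_0=0$, and let $t_i$ be the first time at which more than $(1-\eta)n$ bundles of layer $i$ are complete. For $i\ge2$, at least $\eta n$ bundles of layer $i-1$ finish at time $t_{i-1}$ or later. By the No condition, fewer than $\eta n$ bundles of layer $i$ are started before $t_{i-1}$. Hence, for every $i\in[k]$, more than $(1-2\eta)n$ bundles of layer $i$ are processed entirely in $[t_{i-1},t_i]$. This gives
\[
t_i-t_{i-1}\ge(1-2\eta)n-2\ge n/2.
\]
The makespan is thus at least $kn/2$. The gap is at least $k/4$, and $k$ is arbitrary.

For weighted completion time, give all these jobs weight zero, and add a job of size one and weight one that succeeds them all.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
(a) Use the $m$-layer graph, with $(i,v)$ a unit job that can run only on machine $i$. The schedule above has makespan at most $(1+2m\eta)n$ in the Yes case. In the No case, the same definition of $t_i$ gives $t_i-t_{i-1}\ge(1-2\eta)n$. The ratio tends to $m$ as $\eta\to0$.

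(b) For each $v$, create a hyperedge consisting of the in-neighbors of $v$. In the Yes case it is covered by time $\pi(v)+\eta n$, so the total cost is at most $(1/2+2\eta)n^2$. In the No case, the last $\lceil\eta n\rceil$ vertices of any ordering meet more than $(1-\eta)n$ hyperedges, so the cost is at least $(1-\eta)^2n^2$. For the single-machine problem, make each vertex a job of size one and weight zero. Make each hyperedge a job of size zero and weight one that succeeds its vertices.

(c) Bazzi and Norouzi-Fard~\cite{BN15} prove that NP-hardness of the $k$-partite problem implies NP-hardness of every ratio below $2$ for $P|\mathrm{prec},\mathrm{pmtn},p_j=1|C_{\max}$. Svensson~\cite{Sve11} proves that hardness of every ratio below $2$ for $1|\mathrm{prec}|\sum w_jC_j$ implies the same for $P|\mathrm{prec},p_j=1|C_{\max}$. Apply these results to Theorem~\ref{thm:partite} and part (b).
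\end{proof}

\section{A Gap for Small Sets Containing Many Hyperedges}\label{sec:union}

This section proves Theorem~\ref{thm:union} by a reduction from $4$-colorability. Its notation is independent of the previous sections. After adding isolated vertices, we identify the vertices of the input graph with $\{0,1\}^s$, where $s\ge2$. Let $\F=\F_q$, where the constant $q$ is a large power of $4$. We write $o(1)$ for a quantity that tends to zero as $q\to\infty$, uniformly in the input and in the parameters $\rho,t,t'$ introduced below.

\subsection{Low Degree Along Few Directions}

A multiset $\cD$ of vectors in a finite $\F$-space $U$ is \emph{$\lambda$-spread} if every nonzero linear functional on $U$ vanishes on at most a $\lambda$ fraction of $\cD$. A function $f:U\to\F^c$ has \emph{degree at most $D$ along $\cD$} if, for all $u\in U$ and $y\in\cD$, the map $\tau\mapsto f(u+\tau y)$ is a polynomial map of degree at most $D$.

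\begin{lemma}\label{lem:dir}
In time polynomial in $s$ one can construct a list of at most $qs$ rank-one matrices in $\F^{s\times s}$ such that their span $\cX$ contains all diagonal matrices, and the list is $\lambda_q$-spread in $\cX$, where $\lambda_q=4/(\sqrt q-1)$.
\end{lemma}

\begin{proof}
Put $r=\sqrt q$. The $j$th function field of the Garcia--Stichtenoth tower~\cite{GS96} has genus less than $r^j$. It has a rational place $P_\infty$ and $N=r^j(r-1)$ further rational places. Generator matrices for the evaluation codes of the Riemann--Roch spaces $L(aP_\infty)$ at these places can be computed in polynomial time~\cite{SAKSD01}. Take the least $j$ with $r^j\ge s$, so that $N\le qs$. By Riemann--Roch, the code of $L(2r^jP_\infty)$ has dimension at least $s$.

Take an $s$-dimensional subcode and a generator matrix for it that contains the identity. Let $v_1,\dots,v_N$ be the columns, and list the matrices $v_iv_i^{\mathsf T}$. The diagonal matrix units are among them. The values of a linear functional on the list are the evaluations of a function in $L(4r^jP_\infty)$. So either all of them vanish or at most $4r^j=\lambda_qN$ do. Deleting any zero matrices preserves the spread.
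\end{proof}

\begin{lemma}\label{lem:ltc}
For every $D$ there is an $\alpha_0>0$ with the following property. Let $\cD$ be $\lambda$-spread in $U$, where $1/(q-1)\le\lambda\le\alpha_0$.
\begin{enumerate}
\item[(a)] A function of degree at most $D$ along $\cD$ that vanishes on at least half of $U$ is zero.
\item[(b)] Let $\alpha\le\alpha_0$. Suppose that for each $y\in\cD$, the map $\tau\mapsto f(u+\tau y)$ has degree at most $D$ for all but an $\alpha$ fraction of the points $u$. Then $f$ agrees with a function of degree at most $D$ along $\cD$ on all but a $4\alpha$ fraction of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For real functions on $U$ define $Th(u)=\E_{y\in\cD,\,\tau\ne0}h(u+\tau y)$. The additive characters are eigenfunctions of $T$. A nontrivial character has eigenvalue $(qp-1)/(q-1)$, where $p\le\lambda$ is the fraction of $\cD$ on which the corresponding linear functional vanishes. These eigenvalues have absolute value at most $\lambda$.

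(a) Suppose the support has indicator $h$ and density $\mu>0$. A line through a point of the support in a direction from $\cD$ contains at most $D$ zeros. Therefore $\mu(1-D\lambda)\le\langle h,Th\rangle\le\mu^2+\lambda\mu$. For small $\alpha_0$ this forces $\mu>1/2$.

(b) Let $\omega=(y,\tau_1,\dots,\tau_{D+1})$ range over $y\in\cD$ and distinct nonzero $\tau_i$. Let $P_\omega f(u)$ be the value at $0$ of the polynomial of degree at most $D$ that equals $f(u+\tau_iy)$ at each $\tau_i$. The operators $P_\omega$ are linear combinations of translations, so they commute. Let $b_\omega(u)$ be the indicator of $P_\omega f(u)\ne f(u)$. Put $b=\E_\omega b_\omega$ and $\alpha(f)=\max_\omega\E_ub_\omega(u)\le\alpha$.

Let $g(u)$ be a most frequent value of $P_\omega f(u)$. If $g(u)\ne f(u)$ then $b(u)\ge1/2$, so $f$ and $g$ differ on at most a $2\alpha(f)$ fraction of $U$. Comparing both $P_\omega f$ and $P_{\omega'}f$ with $P_\omega P_{\omega'}f$ gives
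\[
\Pr_\omega[P_\omega f(u)\ne g(u)]\le\Pr_{\omega,\omega'}[P_\omega f(u)\ne P_{\omega'}f(u)]\le2(D+1)\,Tb(u).
\]
Now fix $\omega$ and $u$, and put $\tau_0=0$. Suppose some $\omega'=(y',\tau'_1,\dots,\tau'_{D+1})$ satisfies $g=P_{\omega'}f$ at all $D+2$ points $u+\tau_iy$, and $b_\omega=0$ at all $D+1$ points $u+\tau'_jy'$. Then
\[
P_\omega g(u)=P_\omega P_{\omega'}f(u)=P_{\omega'}P_\omega f(u)=P_{\omega'}f(u)=g(u).
\]
By a union bound for a random $\omega'$, the indicator of $P_\omega g(u)\ne g(u)$ is therefore at most
\[
(D+1)\,Tb_\omega(u)+2(D+1)\sum_{i=0}^{D+1}Tb(u+\tau_iy).
\]
Both $\|Tb_\omega\|_2^2$ and $\|Tb\|_2^2$ are at most $\alpha(f)^2+\lambda^2\alpha(f)$. The triangle inequality in $L_2$ gives, for small $\alpha_0$,
\[
\alpha(g)\le(D+1)^2(2D+5)^2\bigl(\alpha(f)^2+\lambda^2\alpha(f)\bigr)\le\alpha(f)/2.
\]
Repeat the correction. Since $U$ is finite, we reach a function $f^*$ with $\alpha(f^*)=0$, after changing at most a $4\alpha$ fraction of the values. This function has degree at most $D$ along $\cD$.
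\end{proof}

\subsection{Outer Test}

Let $V$ be the space of block-diagonal $2s\times2s$ matrices $x=(X,X')$ with $X,X'\in\cX$. Its diagonal $0/1$ matrices are called \emph{Boolean points}, and they correspond to ordered pairs of graph vertices. Let $\Delta_I$ be the principal minor indexed by $I\subseteq[2s]$, with $\Delta_\emptyset=1$. On Boolean points the $\Delta_I$ are the multilinear monomials, so they form a basis for the functions on these points.

Let $Z=(Z_1,\dots,Z_k)$ consist of the $2s$ functions $x_{ii}^2+x_{ii}$, together with a basis for the span of the off-diagonal entries, viewed as linear functionals on $V$. Then $2s\le k=O(qs)$, and $Z$ vanishes exactly at the Boolean points. Let $\cM_j$ be the span of all products of at most $j$ minors, principal or not.

\begin{lemma}\label{lem:cert}
Let $G:V\to\F$ be a linear combination of products of four principal minors. If $G$ vanishes at all Boolean points, then $G=\sum_iZ_ih_i$ with $h_i\in\cM_5$.
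\end{lemma}

\begin{proof}
Write $\cI_j=\{\sum_iZ_ih_i:h_i\in\cM_j\}$. For $i\in I$, expansion along row $i$ gives $\Delta_I\equiv x_{ii}\Delta_{I\setminus i}$ modulo $\cI_1$. It follows that $x_{ii}\Delta_J\equiv\Delta_{J\cup i}$ modulo $\cI_2$ for every $J$. For $i\notin J$ this is the previous congruence, and for $i\in J$ we have
\[
x_{ii}\Delta_J\equiv x_{ii}^2\Delta_{J\setminus i}\equiv x_{ii}\Delta_{J\setminus i}\equiv\Delta_J.
\]
Thus $\Delta_I\Delta_J\equiv\Delta_{I\setminus i}\Delta_{J\cup i}$ modulo $\cI_3$ for $i\in I$. Moving the elements of $I$ one at a time gives $\Delta_I\Delta_J\equiv\Delta_{I\cup J}$ modulo $\cI_3$. So $G$ is congruent modulo $\cI_5$ to a linear combination of principal minors. That combination vanishes at all Boolean points, and hence is zero.
\end{proof}

Let $E_=$ and $E_\sim$ be the linear combinations of principal minors whose values at the Boolean point $(v,v')$ indicate, respectively, that $v=v'$ and that $v,v'$ are adjacent. Let $U_0=V\times\F^k$. Its size is $q^{O(qs)}$, which is polynomial in the size of the graph. A label $(a,b,g,h)\in\F^4$ is \emph{valid} at $(x,Y)\in U_0$ if
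\begin{equation}\label{eq:valid}
g=E_=(x)\,(a+b)+E_\sim(x)\,\bigl((a+b)^3+1\bigr).
\end{equation}
A labeling $\Phi:U_0\to\F^4$ is valid if all its labels are valid.

To sample a \emph{patch} $p:\F^4\to U_0$, choose a base point $(X,X',Y)\in U_0$, two matrices $y,y'$ from the list in Lemma~\ref{lem:dir}, and $Y'\in\F^k$, all uniformly and independently. Set
\[
x_\theta=(X+\theta_1y,\ X'+\theta_2y'),\qquad p(\theta)=\bigl(x_\theta,\ Y+\theta_3Y'+\theta_4Z(x_\theta)\bigr).
\]
Let $\cL$ be the linear space of polynomial maps $\F^4\to\F^4$ of total degree at most $11$ that have the form
\[
\theta\mapsto\bigl(a(\theta_1),\ b(\theta_2),\ g(\theta_1,\theta_2),\ h(\theta_1,\theta_2,\theta_3)+\theta_4g(\theta_1,\theta_2)\bigr).
\]

\begin{lemma}\label{lem:outer}
There is an absolute constant $c_0>0$ such that the following hold for large $q$.
\begin{enumerate}
\item[(a)] If the graph is $4$-colorable, some valid labeling $\Phi$ has $\Phi\circ p\in\cL$ for every patch $p$.
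\item[(b)] Otherwise, every valid labeling $\Phi$ has $\Pr_p[\Phi\circ p\notin\cL]\ge c_0$.
\item[(c)] For each $\theta$, the point $p(\theta)$ is uniform in $U_0$. Every $f:U_0\to\mathbb R$ of mean zero satisfies $\E_p\bigl(\E_\theta f(p(\theta))\bigr)^2\le2\lambda_q\|f\|_2^2$.
\item[(d)] The map $p$ is injective with probability $1-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use the elements of $\F_4\subseteq\F$ as colors. Extend the coloring to a linear combination $\phi$ of principal minors on $\cX$. Put $a=\phi(X)$ and $b=\phi(X')$, and define $g=G(x)$ by~\eqref{eq:valid}. The function $G$ vanishes at Boolean points, because nonzero elements of $\F_4$ have cube $1$. Take the $h_i$ from Lemma~\ref{lem:cert} and put $h=\sum_iY_ih_i(x)$. On a patch this equals
\[
\sum_i(Y_i+\theta_3Y'_i)\,h_i(x_\theta)+\theta_4G(x_\theta).
\]
Since $y$ and $y'$ have rank one, each minor of $x_\theta$ is affine in $\theta_1$ and in $\theta_2$. The degree bound follows.

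(b) Suppose a valid $\Phi$ fails with probability less than $c_0$. Call $(y,y',Y')$ \emph{good} if the failure probability over the base point is at most $3c_0$. At least $2/3$ of the triples are good. Let $\cD$ be the multiset of vectors $(c_1y,c_2y',c_3Y')$, over good triples and $c_1,c_2,c_3\in\F$. A nonzero functional vanishes on at most a fraction $\frac32\lambda_q+\frac1q\le3\lambda_q$ of $\cD$. The line in such a direction through the base point is $\tau\mapsto p(\tau c_1,\tau c_2,\tau c_3,0)$. For small $c_0$, Lemma~\ref{lem:ltc}(b) gives a labeling $\Phi^*=(a,b,g,h)$ of degree at most $11$ along $\cD$ that differs from $\Phi$ on at most a $12c_0$ fraction of $U_0$.

We claim that $\Phi^*$ satisfies~\eqref{eq:valid} and the following identities at every $u=(x,Y)$, for every good triple and all scalars:
\begin{gather}
a\bigl(u+(0,c_2y',c_3Y')\bigr)=a(u),\qquad b\bigl(u+(c_1y,0,c_3Y')\bigr)=b(u),\label{eq:ab}\\
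h(x,Y+Z(x))=h(x,Y)+g(x,Y).\label{eq:h}
\end{gather}
Each identity holds for $\Phi$ at all but a $3c_0$ fraction of the points $u$, and each reads at most two uniformly distributed points. So it holds for $\Phi^*$ at a fraction at least $1-27c_0\ge1/2$. By Lemma~\ref{lem:ltc}(a), it suffices to check that both sides have degree at most $77$ along $\cD$. This is immediate except for the left side of~\eqref{eq:h}.

When $u$ moves along a line with direction $z\in\cD$, the point $(x,Y+Z(x))$ moves along a curve $u_0+\tau z+\tau(0,N_1)+\tau^2(0,N_2)$ with $N_1,N_2\in\F^k$. At least $2/3$ of all $Y'\in\F^k$ occur in a good triple, so each $(0,N_i)$ is a sum of two members of $\cD$. On the affine space through $u_0$ parametrized by these five directions, $h$ is a polynomial of degree at most $11$ in each parameter. Substituting $(\tau,\tau,\tau,\tau^2,\tau^2)$ gives degree at most $77$, which proves the claim.

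Since $\cD$ spans $U_0$, equation~\eqref{eq:ab} shows that $a$ depends only on $X$ and $b$ only on $X'$. At Boolean points, \eqref{eq:h} gives $g=0$. By~\eqref{eq:valid}, we have $a(v)=b(v)$ for every vertex $v$, and then $(a(v)+a(v'))^3=1$ for every edge $vv'$. Thus $a(v)+a(v')$ is a nonzero element of $\F_4$. Composing $a$ with an $\F_2$-linear projection of $\F$ onto $\F_4$ gives a proper $4$-coloring.

(c) Uniformity holds because the base point is uniform. The expression to be bounded is $\E f(p(\theta))f(p(\theta'))$ for independent uniform $\theta,\theta'$. The event $\theta_3=\theta_3'$ contributes at most $\|f\|_2^2/q$. Outside this event, the $\F^k$-components of the two points are independent and uniform given their $V$-components, so we may replace $f$ by its average over $\F^k$. The $V$-components differ by $(\sigma y,\sigma'y')$ with $\sigma,\sigma'\in\F$ uniform. By Lemma~\ref{lem:dir}, this random walk has eigenvalue at most $\lambda_q$ on each nontrivial character.

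(d) The patch is injective if $Y'$ and $Z(x_\theta)$ are linearly independent for all $\theta_1,\theta_2$. This fails with probability at most $q^2\bigl((2/q)^{2s}+q^{1-k}\bigr)=o(1)$.
\end{proof}

Put $\kappa=12^4$ and consider the following two-prover game. Choose a patch $p$ and independent uniform $\theta^0,\dots,\theta^\kappa\in\F^4$. Alice receives $(p,\theta^1,\dots,\theta^\kappa)$ and returns $\kappa$ labels. Bob receives $u=p(\theta^0)$ and returns one label. They win if Bob's label is valid at $u$, and some $\psi\in\cL$ equals Alice's labels at $\theta^1,\dots,\theta^\kappa$ and equals Bob's label at some point of $p^{-1}(u)$.

\begin{lemma}\label{lem:game}
For large $q$ there is a $\rho=\rho(q)$ such that, if the graph is not $4$-colorable, the $\rho$-fold parallel repetition of this game has value at most $1/q$.
\end{lemma}

\begin{proof}
We may assume that Bob uses a valid labeling $\Phi$. With probability at least $c_0/2$, the patch is injective and $\Phi\circ p\notin\cL$. With probability $q^{-4\kappa}$, Alice's points are a fixed enumeration of a fixed $12\times12\times12\times12$ grid. In that event at most one $\psi\in\cL$ fits her answer, and it differs from $\Phi\circ p$ at $\theta^0$ with probability at least $q^{-4}$. So the game has value at most $1-c_0q^{-4\kappa-4}/2$. By Raz's theorem~\cite{Raz98}, the value of the repeated game decreases exponentially in $\rho$, at a rate that depends only on this bound and on the sizes of the answer sets.
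\end{proof}

\subsection{Hypergraph}

Define the absolute constants $D=11\kappa$, $d_0=(D+1)^2$ and $d=2d_0+1$. Let $t'$ be a positive integer and $t=(d+1)t'$. Put $U=U_0^\rho$ and $\Sigma=(\F^4)^\rho$. A label in $\Sigma$ is valid at $u\in U$ if it is valid in all $\rho$ coordinates.

View $\Sigma$ as an $\F_2$-space. Let $\cQ$ be the space of functions $\Sigma\to\F_2$ of degree at most two, and let $\cA\subseteq\cQ$ be the affine functions. The map $z\mapsto z^3=z\cdot z^2$ is quadratic over $\F_2$. So the labels valid at $u$ are the common zeros of a subspace $\cJ_u\subseteq\cQ$, spanned by the binary coordinates of the equations~\eqref{eq:valid}.

Write $\ev_z\in\cQ^*$ for evaluation at $z\in\Sigma$. For $\Lambda=(\Lambda_1,\dots,\Lambda_t)\in(\cQ^*)^t$, let $\rk\Lambda$ be the codimension in $\cA$ of
\[
\{\ell\in\cA:\ \Lambda_j(\ell\ell')=0\text{ for all $j$ and all }\ell'\in\cA\}.
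\]

\begin{fact}\label{fact:rank}
If $\rk\Lambda=0$, then $\Lambda=0$. If $\rk\Lambda=1$, then $\Lambda=c\cdot\ev_z$ for some $z\in\Sigma$ and some nonzero $c\in\F_2^t$. In that case $\Lambda(1)=c\ne0$.
\end{fact}

\begin{proof}
Products of two affine functions span $\cQ$, which gives the first statement. In rank one, the subspace above is the kernel of a nonzero functional $\xi$, and by symmetry $\Lambda_j(\ell\ell')=c_j\xi(\ell)\xi(\ell')$ with $c\neq0$. The identity $\ell\cdot\ell=\ell\cdot1$ forces $\xi(1)=1$. Hence $\xi$ is evaluation at a point.
\end{proof}

A random \emph{curve} $\Gamma$ consists of patches $p_1,\dots,p_\rho$ and uniform polynomial maps $\vartheta_1,\dots,\vartheta_\rho:\F\to\F^4$ of degree at most $\kappa$, all independent. It defines the points $u(\tau)=(p_j(\vartheta_j(\tau)))_{j\le\rho}\in U$ and the two spaces
\begin{align*}
\cK_\Gamma&=\bigl\{\tau\mapsto(\psi_j(\vartheta_j(\tau)))_{j\le\rho}:\ \psi_1,\dots,\psi_\rho\in\cL\bigr\},\\
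\cW_\Gamma&=\operatorname{span}_{\F_2}\bigl\{\tau\mapsto c\cdot\ev_{\phi(\tau)}:\ c\in\F_2^t,\ \phi\in\cK_\Gamma\bigr\}.
\end{align*}
The first is a linear space of polynomial maps $\F\to\Sigma$ of degree at most $D$.

\begin{lemma}\label{lem:distance}
A nonzero member of $\cW_\Gamma$ vanishes on at most a $\beta=2D/\sqrt q$ fraction of $\F$. Moreover, there is a set of \emph{determining} tuples in $\F^{d_0}$, of density $1-o(1)$ and independent of $\Gamma$, such that no nonzero member of $\cW_\Gamma$ vanishes at all entries of a determining tuple.
\end{lemma}

\begin{proof}
Take a nonzero component $\tau\mapsto\sum_{\phi\in\Psi}\ev_{\phi(\tau)}$ of the given member, where $\Psi\subseteq\cK_\Gamma$. Every $\F_2$-linear function on $\Sigma$ is the trace of an $\F$-linear form. So each member of $\cQ$ is an $\F$-linear combination of monomials $1$, $z_i^{2^a}$ and $z_i^{2^a}z_j^{2^b}$. For one such monomial $P$, the function $F(\tau)=\sum_{\phi\in\Psi}P(\phi(\tau))$ is not identically zero. The binary coordinates of $P$ lie in $\cQ$, so $F$ vanishes wherever the given member does.

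Applying a power of the Frobenius map, we may assume that $P$ is $1$, $z_i$, or $z_iz_j^{2^b}$ with $2^b\le\sqrt q$. Then $F$ lies in one of the $O(\log q)$ spaces
\[
\operatorname{span}_{\F}\{\tau^{i+2^bj}:0\le i,j\le D\},\qquad 1\le 2^b\le\sqrt q.
\]
Each has dimension at most $d_0$ and consists of polynomials of degree at most $\beta q$. This proves the first statement.

Call a tuple determining if no nonzero polynomial in any of these spaces vanishes on it. Reveal the entries of a random tuple one at a time. In each space, a new entry reduces the dimension of the subspace vanishing so far, unless that subspace is already zero, with probability at least $1-\beta$. The total failure probability is $O(d_0\beta\log q)=o(1)$.
\end{proof}

The vertex set of the hypergraph is $A=U\times\cQ^t$. A random hyperedge is generated as follows.
\begin{enumerate}
\item Choose a curve $\Gamma$ and independent uniform $\tau_1,\dots,\tau_d\in\F$. Put $u_i=u(\tau_i)$.
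\item Choose $(R_1,\dots,R_d)\in(\cQ^t)^d$ uniformly subject to $\sum_iR_i(\phi(\tau_i))=0$ for all $\phi\in\cK_\Gamma$.
\item For each $i$, choose $J_i\in\cJ_{u_i}^t$ uniformly. Put $N_i=\sum_{r=1}^{t'}\ell_{ir}\ell'_{ir}$, with $\ell_{ir}\in\cA$ and $\ell'_{ir}\in\cA^t$ uniform. These choices are independent.
\item Output $\{(u_i,\ R_i+J_i+N_i):i\in[d]\}$.
\end{enumerate}
Step 1 is a uniform choice among polynomially many possibilities. Steps 2 and 3 are uniform choices from $\F_2$-spaces of constant size. So in polynomial time we can list a multiset $B$ whose uniform distribution is exactly this distribution.

\subsection{Analysis}

\begin{lemma}\label{lem:complete}
If the graph is $4$-colorable, a vertex set of density $\gamma=2^{-t}$ contains at least a $\delta=2^{t'}\gamma^d$ fraction of the hyperedges.
\end{lemma}

\begin{proof}
Apply the labeling of Lemma~\ref{lem:outer}(a) in each coordinate to get $\sigma:U\to\Sigma$. The set $\{(u,P):P(\sigma(u))=0\}$ has density $2^{-t}$. Fix the choices in Step 1. The map $\tau\mapsto\sigma(u(\tau))$ lies in $\cK_\Gamma$, so the vectors $R_i(\sigma(u_i))$ sum to zero. Their joint distribution is thus uniform on a space of dimension at most $t(d-1)$, and they all vanish with probability at least $2^{-t(d-1)}$. Each $J_i$ vanishes at $\sigma(u_i)$. Independently, all the values $\ell_{ir}(\sigma(u_i))$ are zero with probability $2^{-t'd}$. The product of these probabilities is $2^{t'}\gamma^d$.
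\end{proof}

\begin{lemma}\label{lem:sound}
If the graph is not $4$-colorable, a vertex set of density $\mu$ contains at most a $\mu^d+2\gamma\mu^{d-1}+o(1)$ fraction of the hyperedges.
\end{lemma}

\begin{proof}
Write the indicator of the set on $\{u\}\times\cQ^t$ as
\[
f_u(P)=\sum_{\Lambda\in(\cQ^*)^t}\hat f_u(\Lambda)(-1)^{\sum_j\Lambda_j(P_j)},
\]
and let $m(u)=\hat f_u(0)$. Then $|\hat f_u(\Lambda)|\le m(u)$ and $\sum_\Lambda\hat f_u(\Lambda)^2=m(u)\le1$.

Put $\mu_\Gamma=\E_\tau m(u(\tau))$, which has mean $\mu$. By Lemma~\ref{lem:outer}(c), the walk between two random points of a random patch is positive semidefinite, with nontrivial eigenvalues at most $2\lambda_q$. The same is true of its $\rho$th tensor power. For $\tau\ne\tau'$, the pair $(u(\tau),u(\tau'))$ is a step of this tensor power. Hence $\Var\mu_\Gamma\le2\lambda_q+1/q$, and
\begin{equation}\label{eq:mix}
\E\mu_\Gamma^j=\mu^j+o(1)\qquad\text{for }j\le d.
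\end{equation}

Call $(\tau_1,\dots,\tau_d)$ \emph{generic} if its entries are distinct and every $d_0$ of them form a determining tuple. Other tuples have probability $o(1)$, and we discard them. Fix $\Gamma$ and a generic tuple, and expand $\prod_if_{u_i}(R_i+J_i+N_i)$.

Averaging over $R$ leaves exactly the tuples of frequencies $(\Lambda(\tau_1),\dots,\Lambda(\tau_d))$ with $\Lambda\in\cW_\Gamma$, and each such tuple determines $\Lambda$. Averaging over $J_i$ requires every component of $\Lambda(\tau_i)$ to vanish on $\cJ_{u_i}$. Averaging over one product $\ell_{ir}\ell'_{ir}$ gives the factor $2^{-\rk\Lambda(\tau_i)}$. So the hyperedge lies in the set with probability
\begin{equation}\label{eq:fourier}
\sum_{\substack{\Lambda\in\cW_\Gamma\\ \Lambda(\tau_i)\perp\cJ_{u_i}\ \forall i}}2^{-t'\sum_i\rk\Lambda(\tau_i)}\prod_{i=1}^d\hat f_{u_i}(\Lambda(\tau_i)).
\end{equation}

Consider a nonzero $\Lambda\in\cW_\Gamma$. The vector $c=\Lambda(\tau)(1)$ does not depend on $\tau$. If $c=0$, then more than $d_0$ of the $\Lambda(\tau_i)$ are nonzero by genericity, and each of them has rank at least two by Fact~\ref{fact:rank}. If $c\ne0$, all $\Lambda(\tau_i)$ are nonzero. So either the total rank is at least $d+1$, or every $\Lambda(\tau_i)$ has rank one. This leaves three kinds of terms in~\eqref{eq:fourier}.

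\subparagraph*{The zero term.}
Its expectation is at most $\E\prod_im(u_i)=\E\mu_\Gamma^d=\mu^d+o(1)$.

\subparagraph*{Total rank at least $d+1$.}
These terms carry a factor of at most $2^{-t'(d+1)}=\gamma$. Fix $\Gamma$, and put
\[
w(\Lambda)=\E_\tau|\hat f_{u(\tau)}(\Lambda(\tau))|\le\mu_\Gamma.
\]
Call $\Lambda$ \emph{heavy} if $w(\Lambda)^2\ge2\beta$, and let $H$ be the number of heavy members of $\cW_\Gamma$. Give $\F\times(\cQ^*)^t$ the product of the uniform and counting measures. The indicators of the graphs of the members of $\cW_\Gamma$ are unit vectors. By Lemma~\ref{lem:distance}, their pairwise inner products lie in $[0,\beta]$, so the Gram matrix of the heavy ones has norm at most $1+H\beta$. The function $(\tau,\xi)\mapsto|\hat f_{u(\tau)}(\xi)|$ has squared norm $\mu_\Gamma$, and its inner products with these vectors are the $w(\Lambda)$. Therefore
\[
2\beta H\le\sum_{\Lambda\text{ heavy}}w(\Lambda)^2\le(1+H\beta)\mu_\Gamma.
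\]
It follows that $H\beta\le1$, so the middle sum is at most $2\mu_\Gamma$. After averaging over the $\tau_i$, the heavy terms contribute at most $\gamma\sum_{\Lambda\text{ heavy}}w(\Lambda)^d\le2\gamma\mu_\Gamma^{d-1}$.

For the other terms, take absolute values and require only that $(\tau_1,\dots,\tau_{d_0})$ and $(\tau_{d_0+1},\dots,\tau_{2d_0})$ be determining. Averaging over $\tau_d$ gives the factor $w(\Lambda)\le\sqrt{2\beta}$. Each of the two blocks determines $\Lambda$, so Cauchy--Schwarz and Parseval give
\begin{equation}\label{eq:cs}
\sum_\Lambda\prod_{i\le2d_0}|\hat f_{u_i}(\Lambda(\tau_i))|\le
\Bigl(\sum_\Lambda\prod_{i\le d_0}\hat f_{u_i}(\Lambda(\tau_i))^2\Bigr)^{\frac12}
\Bigl(\sum_\Lambda\prod_{d_0<i\le2d_0}\hat f_{u_i}(\Lambda(\tau_i))^2\Bigr)^{\frac12}\le1.
\end{equation}
By~\eqref{eq:mix}, the terms of total rank at least $d+1$ contribute at most $2\gamma\mu^{d-1}+o(1)$ in all.

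\subparagraph*{All ranks equal to one.}
Here $\Lambda(\tau_i)=c\cdot\ev_{z_i}$ with $c\ne0$, and $z_i$ is valid at $u_i$. Choose $j$ with $c_j=1$, and write the $j$th component of $\Lambda$ as $\sum_{\phi\in\Psi}\ev_{\phi(\tau)}$. Applying it to linear functions shows that $z_i=\phi^*(\tau_i)$ for all $i$, where $\phi^*=\sum_{\phi\in\Psi}\phi\in\cK_\Gamma$.

Define a random label at $u\in U$ by choosing $z$ with probability $\sum_{c\ne0}\hat f_u(c\cdot\ev_z)^2$, and an arbitrary label with the remaining probability. Apply~\eqref{eq:cs} to the present terms only. It shows that the square of their sum is at most the probability that independent random labels at $u_1,\dots,u_{d_0}$ are valid and agree with a member of $\cK_\Gamma$.

Since $d_0\ge\kappa+1$, this event implies the same event for the first $\kappa+1$ points. For fixed distinct $\tau_1,\dots,\tau_{\kappa+1}$, the values $\vartheta_j(\tau_i)$ are independent and uniform. So the average of this probability over $\Gamma$ is at most the winning probability in the repeated game when Alice draws random labels at $u_1,\dots,u_\kappa$ and Bob draws one at $u_{\kappa+1}$. By Lemma~\ref{lem:game} and Jensen's inequality, these terms contribute at most $q^{-1/2}=o(1)$.

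Adding the three contributions proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:union}]
Given $C$, choose $t'$ with $2^{t'}\ge4C^{d+1}$. This fixes $\gamma$ and $\delta$, and both are powers of $1/2$ that are at most $1/C$. Next choose $q$ so large that the error in Lemma~\ref{lem:sound} is at most $\gamma^d$. Finally take $\rho$ from Lemma~\ref{lem:game}. The Yes case is Lemma~\ref{lem:complete}. In the No case, the fraction of hyperedges inside a set of density at most $C\gamma$ is at most
\[
C^d\gamma^d+2C^{d-1}\gamma^d+\gamma^d\le4C^d\gamma^d\le\delta/C.\qedhere
\]
\end{proof}

\end{document}
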